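\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Law}{Law}

\title[Equilibrium states of the quantum XY model]{Periodic Equilibrium States and the Absence of First-Order Transitions in the Quantum XY Model}
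\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all periodic KMS states of the spin-$\frac12$ XY model on $\Z^d$, $d\ge2$, at every positive temperature and in every transverse field. The model may be isotropic or anisotropic, so hard-core bosons and the transverse-field Ising model are both included. The periodic states are the mixtures of the images of one extremal, translation-invariant state under the spin symmetry. This establishes the classification predicted by Benassi, Lees, and Ueltschi. It follows that the periodic state is unique exactly when the spontaneous magnetization vanishes, that Gibbs states on tori converge, and that the pressure is continuously differentiable. The main step applies to all KMS states, periodic or not: on observables that respect the symmetry, they agree asymptotically outside a set of locations of density zero. We prove this by exchanging infinite strands between two copies of the imaginary-time path measure.
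\end{abstract}

\maketitle

\section*{Outline of Manuscript}

The quantum XY model can have several equilibrium states at low temperature, because its spin symmetry can break. We ask whether this is the only way for periodic phases to coexist, and we show that it is.

\subsection*{Section \ref{intro} (\textit{Introduction: Definitions and Main Questions})}
We define the model, quote the facts about KMS states that we need, and state the results.
\begin{itemize}
\item Theorem \ref{main}: The extremal periodic states form one orbit of the symmetry group.
\item Corollary \ref{smooth}: The thermodynamic limit exists, and the pressure is $C^1$.
\end{itemize}

\subsection*{Sections \ref{rigid_sec} and \ref{app_sec} (\textit{rigidity and its applications})}
Both results are deduced from the following.
\begin{itemize}
\item Theorem \ref{rigid}: In any KMS state, an invariant observable has nearly the same expectation at most locations, and this value does not depend on the state.
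\end{itemize}

\subsection*{Sections \ref{path_sec}--\ref{final_sec} (\textit{remaining proofs})}
Section \ref{path_sec} sets up path measures, and Section \ref{strand_sec} studies the curves along which two path configurations disagree. The core of the argument is in Section \ref{compare_sec}, which treats separately the cases of infinitely many and finitely many infinite curves. Section \ref{final_sec} returns to quantum states.

\section{Introduction: Definitions and Main Questions}\label{intro}

\subsection{The quantum XY model}
Throughout, $d\ge2$, $\beta\in(0,\infty)$, $\gamma\in(-1,1]$, and $h\in\R$. Each $x\in\Z^d$ carries a copy of $\mathbb C^2$ with Pauli matrices $\sigma^1_x,\sigma^2_x,\sigma^3_x$. For finite $\Lambda\subset\Z^d$, let $E(\Lambda)$ be the set of nearest-neighbor edges with both endpoints in $\Lambda$, and $\partial\Lambda$ the set of those with exactly one. The Hamiltonian is
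\begin{equation}
H_\Lambda\coloneqq-\sum_{e\in E(\Lambda)}K_e-h\sum_{x\in\Lambda}\sigma^3_x,
\qquad K_{\{x,y\}}\coloneqq\sigma^1_x\sigma^1_y+\gamma\,\sigma^2_x\sigma^2_y.
\end{equation}
The isotropic case $\gamma=1$ is the hard-core Bose gas with chemical potential $2h$. The case $\gamma=0$ is the transverse-field Ising model.

We write $\Lambda_n=[-n,n]^d\cap\Z^d$, and a \emph{cube} is a translate of some $\Lambda_n$. An operator is \emph{local} if it acts on finitely many sites, and $A_z$ is the translate of $A$ by $z$. We use the basis $|\xi\rangle$, $\xi\in\{0,1\}^\Lambda$, in which $\sigma_x^3=2\xi_x-1$, and we call $x$ \emph{occupied} if $\xi_x=1$.

Let $R_\theta$ be the rotation of all spins about the third axis. It multiplies a \emph{matrix unit} $|\xi\rangle\langle\xi'|$ by $e^{iq\theta}$, where $q=\sum_x(\xi_x-\xi'_x)$. The Hamiltonian is preserved by $R_\theta$ for $\theta$ in the group
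\[
G\coloneqq\R/2\pi\Z\quad\text{if }\gamma=1,\qquad G\coloneqq\{0,\pi\}\quad\text{if }\gamma<1.
\]
An operator is \emph{invariant} if it is fixed by $R_\theta$ for all $\theta\in G$.

\subsection{KMS states}
Equilibrium in infinite volume is described by the KMS states at inverse temperature $\beta$; see \cite[Secs.~5.3 and 6.2]{BR}. Translations and the rotations in $G$ map KMS states to KMS states. A state is \emph{periodic} if it is preserved by a finite-index subgroup of translations. A KMS state is \emph{extremal} if it is an extreme point of the set of all KMS states. We write $D(\cdot\|\cdot)$ for relative entropy, classical or quantum. We will use only the following standard properties.

\begin{known}[{\cite[Secs.~2.6, 5.3, 6.2]{BR}, \cite{Araki}}]\label{kms}\leavevmode
\begin{enumerate}
\item[(a)] Each KMS state is the barycenter of a unique probability measure on the extremal KMS states.
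\item[(b)] If $\varphi$ is extremal and $A,B$ are local, then $\varphi(A_zB)-\varphi(A_z)\varphi(B)\to0$ as $|z|\to\infty$.
\item[(c)] Every limit point of Gibbs states on growing tori, with parameters converging to $(\beta,h)$, is a KMS state for $(\beta,h)$.
\item[(d)] The restriction $\omega_\Lambda$ of any KMS state to a finite set $\Lambda$ satisfies
\[
D\big(\omega_\Lambda\,\big\|\,e^{-\beta H_\Lambda}/\Tr e^{-\beta H_\Lambda}\big)\le4\beta|\partial\Lambda|.
\]
\end{enumerate}
\end{known}

Part (d) comes from Araki's Gibbs condition. Removing the interaction across $\partial\Lambda$ turns $\omega$ into a state whose restriction to $\Lambda$ is the finite-volume Gibbs state, and a perturbation of norm at most $2|\partial\Lambda|$ costs relative entropy at most $4\beta|\partial\Lambda|$.

\subsection{Symmetry breaking and coexistence}
The \emph{spontaneous magnetization} is
\[
m^*\coloneqq\sup\{\omega(\sigma^1_0):\omega\text{ is a translation-invariant KMS state}\}.
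\]
Dyson, Lieb, and Simon \cite{DLS} proved that the isotropic model orders when $d\ge3$, $h=0$, and $\beta$ is large.

\begin{question}\label{q1}
Do all translation-invariant KMS states arise from a single extremal state by applying the symmetry and taking mixtures?
\end{question}

Benassi, Lees, and Ueltschi \cite[Sec.~2]{BLU} predicted this picture for the isotropic model. Extending an inequality of Gallavotti \cite{Gallavotti}, they showed that products of $\sigma^1$'s, and products of $\sigma^2$'s, have limiting expectations under plus boundary conditions when $h=0$. Our main result answers the question at all temperatures and in all fields.

\begin{thm}\label{main}
There is an extremal, translation-invariant KMS state $\omega^+$ with $\omega^+(\sigma_0^1)=m^*$ such that the following hold.
\begin{enumerate}
\item[(a)] The periodic KMS states are exactly the states $\int_G\omega^+\circ R_\theta\,\nu(\dd\theta)$, where $\nu$ is a probability measure on $G$. In particular, they are all translation-invariant.
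\item[(b)] If $m^*>0$, the states $\omega^+\circ R_\theta$, $\theta\in G$, are distinct. If $m^*=0$, they coincide, and $\omega^+$ is the only periodic KMS state.
\end{enumerate}
\end{thm}

For example, if $d=2$ and $\gamma=1$, then $m^*=0$ by the Mermin--Wagner theorem \cite{FP}. The planar isotropic model therefore has a unique periodic KMS state at every positive temperature.

\subsection{Regularity of the pressure}
The pressure is $p(\beta,h)=\lim_n|\Lambda_n|^{-1}\log\Tr e^{-\beta H_{\Lambda_n}}$. By convexity it is differentiable almost everywhere. A point of non-differentiability would be a first-order transition, with latent heat or a jump in the particle density.

\begin{question}\label{q2}
Is the pressure differentiable everywhere?
\end{question}

\begin{cor}\label{smooth}
The Gibbs states on the tori $(\Z/n\Z)^d$ converge as $n\to\infty$, and the limit depends continuously on $(\beta,h)$. The pressure is continuously differentiable on $(0,\infty)\times\R$.
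\end{cor}

\begin{remark}
We do not treat ground states or higher spin. We also do not classify non-periodic KMS states, and we do not prove that the finite-volume plus states of \cite{BLU} converge on the whole algebra. Theorem \ref{main} characterizes $\omega^+$ as the unique translation-invariant KMS state of maximal magnetization.
\end{remark}

\section{Rigidity of Invariant Observables}\label{rigid_sec}

\subsection{Statement of theorem}
Fix a limit point $\bar\omega$ of the Gibbs states on tori. It is a KMS state, and it is preserved by translations and by $G$.

\begin{thm}\label{rigid}
For every KMS state $\omega$ and every invariant local operator $A$,
\[
\lim_{n\to\infty}\frac1{|\Lambda_n|}\sum_{z\in\Lambda_n}|\omega(A_z)-\bar\omega(A)|=0.
\]
\end{thm}

For the remaining observables we use a Gaussian-type inequality, proved in Section \ref{wick_sec}.

\begin{lemma}\label{wick}
Let $V$ be a matrix unit on a cube $\Delta$, and suppose $\Delta+z$ is disjoint from $\Delta$. Then $\bar\omega(V_zV^*)\ge0$. If $V$ is not invariant, then also
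\[
\bar\omega(V_zV^*)\le\sum_{x\in\Delta+z}\ \sum_{y\in\Delta}\bar\omega(\sigma^1_x\sigma^1_y).
\]
\end{lemma}

\subsection{Idea of proof and earlier work}
In imaginary time, a Gibbs state is a measure on trajectories. Two trajectories disagree along disjoint curves, which we call strands, and exchanging the trajectories along a strand preserves their joint weight. If all strands were finite, the two trajectories would have the same law. So the work lies in the infinite strands.

When there are infinitely many, we exchange them gradually. A local surgery shows that all infinite strands have the same statistics. The effect per unit length of exchanging a strand is such a statistic, and it changes sign when that strand is exchanged. This forces it to be zero.

When there are finitely many, we cut each strand at two distant points and exchange the arc between them. This plants a large droplet of one phase inside the other. The cuts correspond to inserting an operator of norm one, which cannot make a rare event likely. So the two phases cannot differ.

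For the classical Ising model, Lebowitz \cite{Lebowitz} answered the analogue of Question \ref{q1} wherever the pressure is differentiable in $\beta$. Bodineau \cite{Bodineau} and Raoufi \cite{Raoufi} removed this condition, the critical point being covered by \cite{ADS}. Conditional results for the plane rotator appear in \cite{MMP,Pfister}. In the quantum setting, Bj\"ornberg \cite{Bjornberg} proved that the critical magnetization vanishes when $\gamma=0$. The closest works on the XY model are \cite{BLU} and the recent preprint \cite{GCI}, which develops geometric correlation inequalities and considers uniqueness and rotation invariance of translation-invariant KMS states in the disordered regime. Theorem \ref{main} also covers the ordered phase and the critical point.

Several of our tools are borrowed. Switching between two replicas is the basis of the random current method; space-time versions appear in \cite{BG,CI}. Exchanging infinite components at no cost in specific entropy goes back to Sheffield \cite{Sheffield}. Chandgotia, Sheffield, and Wolfram \cite{CSW} applied it to infinite paths in the three-dimensional double dimer model, and used surgery to rule out paths of different slopes. Proposition \ref{indist} extends that idea from slopes to all statistics, in the spirit of Lyons and Schramm \cite{LS}. Lemma \ref{dlr} is the classical passage from zero specific relative entropy to the Gibbs property \cite[Chap.~15]{Georgii}.

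\section{Applications of Rigidity}\label{app_sec}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal X$ be the set of extremal KMS states that agree with $\bar\omega$ on all invariant local operators. Suppose $\omega$ is a KMS state preserved by a finite-index subgroup $\Gamma\subset\Z^d$. Let $\mathsf M$ be the measure that represents it in Theorem \ref{kms}(a). By uniqueness, $\mathsf M$ is $\Gamma$-invariant. Hence, for invariant local $A$,
\[
\int|\varphi(A)-\bar\omega(A)|\,\mathsf M(\dd\varphi)
=\int\frac1{|\Gamma\cap\Lambda_n|}\sum_{z\in\Gamma\cap\Lambda_n}|\varphi(A_z)-\bar\omega(A)|\,\mathsf M(\dd\varphi).
\]
The right side tends to $0$ by Theorem \ref{rigid}. The invariant local operators have a countable basis, so $\mathsf M(\mathcal X)=1$. Taking $\omega=\bar\omega$ shows that $\mathcal X$ is nonempty.

If $\varphi\in\mathcal X$, then the Haar average of $\varphi\circ R_\theta$ over $G$ equals $\bar\omega$. This is a decomposition of $\bar\omega$ into extremal states. By uniqueness again, $\mathcal X$ is a single $G$-orbit.

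We next show that each $\varphi\in\mathcal X$ is translation-invariant. Translations preserve $\mathcal X$, so each coordinate shift acts on $\varphi$ as some rotation. Consequently, for each matrix unit $V$ there is a character $\chi$ of $\Z^d$ with $\varphi(V_z)=\chi(z)\varphi(V)$. The operator $V_zV^*$ is invariant, so Theorem \ref{kms}(b) gives
\begin{equation}\label{cluster}
\bar\omega(V_zV^*)=\varphi(V_zV^*)=\chi(z)|\varphi(V)|^2+o(1)\quad\text{as }|z|\to\infty.
\end{equation}
The left side is nonnegative by Lemma \ref{wick}. If $\varphi(V)\ne0$, it follows that $\chi(z)\to1$, which forces $\chi\equiv1$. In either case $\varphi(V_z)=\varphi(V)$ for all $z$.

Let $\omega^+$ maximize $\varphi(\sigma_0^1)$ over the orbit $\mathcal X$. We have proved (a), and (a) implies $\omega^+(\sigma^1_0)=m^*$.

If $m^*>0$, then $\omega^+$ does not vanish on the one-site matrix unit $|1\rangle\langle0|$, which $R_\theta$ multiplies by $e^{i\theta}$. So the rotated states are distinct. Suppose instead that $m^*=0$. Since $R_\pi$ negates $\sigma^1_0$, every $\varphi\in\mathcal X$ has $\varphi(\sigma^1_0)=0$. By Theorem \ref{kms}(b) and dominated convergence, $\bar\omega(\sigma^1_x\sigma^1_y)\to0$ as $|x-y|\to\infty$. Lemma \ref{wick} and \eqref{cluster} now give $\omega^+(V)=0$ for each non-invariant matrix unit $V$. Thus $\omega^+$ is preserved by $G$.
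\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
Take Gibbs states on any growing sequence of tori, with parameters converging to $(\beta,h)$. Every limit point is a KMS state preserved by translations and by $G$. By Theorem \ref{rigid} it agrees with $\bar\omega$ on invariant operators, and by averaging over $G$ it equals $\bar\omega$. Since the sequence of parameters was arbitrary, the expectation of each local operator converges locally uniformly in $(\beta,h)$ to a continuous limit.

On a torus, the partial derivatives of the pressure in $\beta$ and $h$ are the expectations of $\sum_{i=1}^dK_{\{0,e_i\}}+h\sigma^3_0$ and of $\beta\sigma_0^3$. These converge locally uniformly, and the pressures converge to $p$. Hence $p$ is $C^1$.
\end{proof}

\section{Path Measures}\label{path_sec}

\subsection{Finite volume}
Let $\T=\R/\beta\Z$. The operator $K_e$ flips the occupation at both endpoints of $e$. Its matrix element is $1+\gamma$ if the two flips have opposite signs, and $1-\gamma$ otherwise. Accordingly, a \emph{jump} consists of an edge, a time in $\T$, and a sign for each endpoint, and its \emph{weight} is this matrix element. When $\gamma=1$ we allow only opposite signs, so that each jump moves a particle along its edge.

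A \emph{configuration} $\eta$ in a finite set $\Lambda$ consists of finitely many jumps on $E(\Lambda)\cup\partial\Lambda$ at distinct times, together with right-continuous functions $\eta_x\colon\T\to\{0,1\}$, $x\in\Lambda$. The function $\eta_x$ changes exactly at the jumps incident to $x$, with the prescribed signs. Let $\m_\Lambda$ be the measure obtained by summing over the discrete data and integrating over the jump times, with density
\[
\prod_{\text{jumps}}(\text{weight})\cdot\exp\Big(h\sum_{x\in\Lambda}\int_\T(2\eta_x(t)-1)\,\dd t\Big).
\]
For a jump on $\partial\Lambda$, the weights of the two possible outer signs add up to $2$. So by the Dyson expansion, the total mass of $\m_\Lambda$ is
\[
Z_\Lambda=\Tr e^{-\beta\hat H_\Lambda},\qquad
\hat H_\Lambda\coloneqq H_\Lambda-2\sum_{e\in\partial\Lambda}\sigma^1_{x(e)},
\]
where $x(e)$ is the endpoint of $e$ in $\Lambda$. Put $\pi_\Lambda=\m_\Lambda/Z_\Lambda$, and let $\langle\cdot\rangle_\Lambda$ be the Gibbs state of $\hat H_\Lambda$.

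To \emph{insert} an operator $O$ at time $t$, we allow the functions $\eta_x$ an additional discontinuity at $t$ and multiply the density by $\langle\eta(t)|O|\eta(t-)\rangle$. The resulting measure $\m^O_\Lambda$ has total mass $Z_\Lambda\langle O\rangle_\Lambda$.

Let $b$ denote the set of jumps on $\partial\Lambda$. Then $\m_\Lambda(\dd\eta)=\ell(\dd b)\,\m^b_\Lambda(\dd\eta)$, where $\ell$ is weighted Lebesgue measure on sets of jumps. The measure $\ell$ is a product over edges, with mass $e^{4\beta}$ per edge, and it gives mass $1$ to the empty set. We define $\m_\Lambda^{b,O}$ in the same way. Let $Z_\Lambda^b$ be the total mass of $\m^b_\Lambda$, and put $\pi_\Lambda^b=\m_\Lambda^b/Z^b_\Lambda$ when this mass is positive.

H\"older's inequality for traces says that, for self-adjoint $H$,
\begin{equation}\label{holder}
\big|\Tr\big(O_1e^{-t_1H}\cdots O_ke^{-t_kH}\big)\big|\le\Tr e^{-\beta H}\prod_i\|O_i\|
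\qquad\text{if }t_i\ge0,\ \sum_it_i=\beta.
\end{equation}
Since $Z^\varnothing_\Lambda=\Tr e^{-\beta H_\Lambda}$, we obtain
\begin{equation}\label{Zbounds}
Z_\Lambda^b\le Z_\Lambda^\varnothing\le Z_\Lambda\le e^{2\beta|\partial\Lambda|}Z_\Lambda^\varnothing.
\end{equation}

For $\Delta\subset\Lambda$, the \emph{restriction} $\eta_\Delta$ consists of $(\eta_x)_{x\in\Delta}$ and the jumps on $E(\Delta)\cup\partial\Delta$. The \emph{interior} of $\Delta$ consists of $(\eta_x)_{x\in\Delta}$ and the jumps on $E(\Delta)$. Everything else is the \emph{exterior}, which includes the set $b$ of jumps on $\partial\Delta$. The density factorizes, so $\pi_\Lambda$ has a Markov property: given the rest of the configuration, the interiors of disjoint sets $\Delta_i$ are independent with laws $\pi_{\Delta_i}^{b_i}$.

\begin{lemma}\label{decouple}
Let $\Delta_1,\dots,\Delta_N\subset\Lambda$ be disjoint translates of $\Delta$. For any probability measure $\nu$ on configurations in $\Lambda$, the marginals $\nu_{\Delta_i}$ satisfy
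\[
\sum_{i=1}^ND(\nu_{\Delta_i}\|\pi_{\Delta_i})\le2D(\nu\|\pi_\Lambda)+12\beta\big(|\partial\Lambda|+N|\partial\Delta|\big).
\]
\end{lemma}

\begin{proof}
Let $f_i\ge0$ be a bounded function of $\eta_{\Delta_i}$. Put $\Delta_0=\Lambda\setminus\bigcup_{i\ge1}\Delta_i$ and $f_0=1$. The set $\bigcup_{i\ge0}\partial\Delta_i$ has $k\le|\partial\Lambda|+N|\partial\Delta|$ edges, and each lies in at most two of the sets $\partial\Delta_i$. Integrating over the jumps $b$ on these edges,
\[
\m_\Lambda\Big(\prod_if_i\Big)=\int\ell(\dd b)\prod_{i\ge0}\m^b_{\Delta_i}(f_i).
\]
Finner's inequality \cite{Finner} states that $\E\prod_i\phi_i\le\prod_i(\E\phi_i^2)^{1/2}$ for nonnegative functions of independent variables, provided each variable enters at most two of them. We apply it to the probability measure $e^{-4\beta k}\ell$. By Cauchy--Schwarz and \eqref{Zbounds}, $\m^b_{\Delta_i}(f_i)^2\le Z^\varnothing_{\Delta_i}\m^b_{\Delta_i}(f_i^2)$. Therefore
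\[
\m_\Lambda\Big(\prod_if_i\Big)\le e^{4\beta k}\prod_{i\ge0}\big(Z^\varnothing_{\Delta_i}Z_{\Delta_i}\pi_{\Delta_i}(f_i^2)\big)^{1/2}
\le e^{6\beta k}Z_\Lambda\prod_{i\ge1}\pi_{\Delta_i}(f_i^2)^{1/2},
\]
where the last step uses \eqref{Zbounds} and $\prod_iZ^\varnothing_{\Delta_i}\le Z_\Lambda$. Now take $f_i=e^{g_i/2}$. The variational formula for relative entropy gives
\[
\sum_i\big(\nu(g_i)-\log\pi_{\Delta_i}(e^{g_i})\big)\le2D(\nu\|\pi_\Lambda)+12\beta k,
\]
and we optimize over bounded $g_i$.
\end{proof}

\subsection{Infinite volume}
A configuration on $\Z^d$ is a consistent family of configurations in cubes. To handle non-periodic states, we carry along a field of signs $c\in\{-1,0,1\}^{\Z^d}$.

\begin{defn}
Let $\zeta=(\eta^1,\dots,\eta^r)$ be random configurations on $\Z^d$, with $r\in\{1,2\}$. The pair $(c,\zeta)$ is \emph{thermal} if its law is translation-invariant and
\[
D\big(\Law(c_{\Lambda_n},\zeta_{\Lambda_n})\,\big\|\,\Law(c_{\Lambda_n})\otimes\pi_{\Lambda_n}^{\otimes r}\big)=o(|\Lambda_n|).
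\]
\end{defn}

The number of jumps has exponential moments under $\pi_{\Lambda_n}$. So in a thermal pair, the expected number of jumps per edge is finite. By absolute continuity, the jump times are almost surely distinct and avoid any fixed time.

\begin{lemma}\label{limit}
Let $n_j\to\infty$, and let $\eta^{(j)}$ have a law $\nu_j$ with $D(\nu_j\|\pi_{\Lambda_{n_j}})=o(|\Lambda_{n_j}|)$. Let $c^{(j)}$ be deterministic sign fields. View $(c^{(j)},\eta^{(j)})$ from a uniformly random site of $\Lambda_{n_j}$. Along a subsequence, the expectations of all bounded measurable local functions converge to those of a thermal pair $(c,\eta)$.
\end{lemma}

\begin{proof}
Fix a cube $\Delta$. Its translates inside $\Lambda_{n_j}$ fall into $|\Delta|$ families of disjoint translates. Applying Lemma \ref{decouple} to each family, we see that the average of $D((\nu_j)_{\Delta+z}\|\pi_{\Delta+z})$ over these translates is at most $12\beta|\partial\Delta|+o(1)$. The random translate lies inside $\Lambda_{n_j}$ with probability tending to one. Conditionally on this event, the shifted pair satisfies
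\[
D\big(\Law(c_\Delta,\eta_\Delta)\,\big\|\,\Law(c_\Delta)\otimes\pi_\Delta\big)\le12\beta|\partial\Delta|+o(1),
\]
because $c_\Delta$ is a function of the shift. Bounded entropy makes the densities uniformly integrable, hence relatively weakly compact in $L^1$. A diagonal argument and Kolmogorov's extension theorem give a limit, which is translation-invariant. The entropy bound passes to the limit by lower semicontinuity.
\end{proof}

\begin{lemma}\label{dlr}
Let $(c,\zeta)$ be thermal and $\Delta$ a cube. Given $c$ and the exterior of $\Delta$, the interior has law $\pi_\Delta^{b^1}\otimes\dots\otimes\pi_\Delta^{b^r}$, where $b^i$ is the set of jumps of $\eta^i$ on $\partial\Delta$.
\end{lemma}

\begin{proof}
Fix a cube $\Delta'\supset\Delta$. Consider the conditional law of the interior of $\Delta$ given the rest of $(c_{\Delta'},\zeta_{\Delta'})$, and let $\delta$ be its expected relative entropy with respect to the claimed law. Place $N\asymp|\Lambda_n|$ disjoint translates of $\Delta'$ in $\Lambda_n$. Reveal everything in $\Lambda_n$ except the interiors of the corresponding translates of $\Delta$, and then reveal these one at a time. By the chain rule, the Markov property of $\pi_{\Lambda_n}$, and convexity, the entropy in the definition of a thermal pair is at least $N\delta$. So $\delta=0$. This holds for every $\Delta'$, which proves the claim.
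\end{proof}

\subsection{The cost of an insertion}
Apply Lemma \ref{limit} with $\nu_j=\pi_{\Lambda_j}$ and $c^{(j)}\equiv0$, and fix a limiting law $\mu$ for $\eta$. We also fix
\[
I\coloneqq[-\beta/4,\beta/4],\qquad t_0\coloneqq\beta/2.
\]
A function or event is \emph{half-time} if it depends only on the occupations and jumps at times in $I$.

Let $\Delta$ be a cube, and let $O$ be a product of operators $\sigma^1_x$ with $x\in\Delta$, inserted at time $t_0$. For a half-time event $\mathsf A$ determined by $\eta_\Delta$, define two functions of the jumps $b$ on $\partial\Delta$:
\[
Q\coloneqq\m_\Delta^{b,O}(1)/Z_\Delta^b,\qquad Q^{\mathsf A}\coloneqq\m_\Delta^{b,O}(\mathsf A)/Z_\Delta^b.
\]
Both are set to $0$ if $Z^b_\Delta=0$.

\begin{lemma}\label{insert}
\textup{(a)} For every thermal pair $(c,\eta)$, we have $\E Q\le1$. \textup{(b)} We have $\mu(Q^{\mathsf A})\le\mu(\mathsf A)^{1/2}$.
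\end{lemma}

\begin{proof}
(a) Take $N\asymp|\Lambda_n|$ disjoint translates $\Delta+z$ in $\Lambda=\Lambda_n$. For any subfamily, integrating out the interiors gives $\pi_\Lambda(\prod Q_z)\le\langle\prod O_z\rangle_\Lambda\le1$. Hence $\pi_\Lambda(\prod_z(1+\lambda Q_z))\le(1+\lambda)^N$ for $\lambda>0$. The variational formula for entropy then gives
\[
N\,\E\log(1+\lambda Q)\le o(|\Lambda_n|)+N\log(1+\lambda).
\]
Let $n\to\infty$, divide by $\lambda$, and apply Fatou's lemma as $\lambda\downarrow0$.

(b) Let $\Lambda\supset\Delta$ and write $\hat H=\hat H_\Lambda$. Let $U$ be the matrix whose entries are the total weights of trajectories over $I$ that lie in $\mathsf A$ and have prescribed initial and final occupations. Entrywise, $0\le U\le e^{-\beta\hat H/2}$, and the latter matrix is symmetric. So $\|U\|_2^2\le\Tr(Ue^{-\beta\hat H/2})=\m_\Lambda(\mathsf A)$, where $\|\cdot\|_p$ is the Schatten norm. Therefore
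\[
\m_\Lambda(Q^{\mathsf A})\le\m_\Lambda^O(\mathsf A)=\Tr\big(Ue^{-\beta\hat H/4}Oe^{-\beta\hat H/4}\big)
\le\|U\|_2\,\|e^{-\beta\hat H/4}\|_4^2\le\big(\m_\Lambda(\mathsf A)Z_\Lambda\big)^{1/2}.
\]
That is, $\pi_\Lambda(Q^{\mathsf A})\le\pi_\Lambda(\mathsf A)^{1/2}$. By Jensen's inequality, this survives averaging over translates. We pass to the limit with $Q^{\mathsf A}$ truncated, and then remove the truncation.
\end{proof}

\section{Strands}\label{strand_sec}

\subsection{Switching}\label{wick_sec}
Let $\zeta=(\eta^1,\eta^2)$ be two configurations, called \emph{replicas}, with distinct jump times. Consider the maximal time intervals on which $\eta^1_x\ne\eta^2_x$. A jump of either replica on $\{x,y\}$ is an endpoint of exactly one such interval at $x$ and exactly one at $y$. Joining the intervals along the jumps produces disjoint curves, the \emph{strands}. A site at which the replicas disagree at all times counts as a loop. On $\Z^d$, each strand is a finite loop or a bi-infinite path. In a finite set, each strand is a loop or a path between two boundary jumps.

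To \emph{switch} a strand, exchange $\eta^1$ and $\eta^2$ on its intervals and give each of its jumps to the other replica. The result is again a pair of configurations. Indeed, at an endpoint of a jump, switching exchanges the transitions
\[
(1,0)\to(0,0)\ \text{ and }\ (0,1)\to(0,0),\qquad(1,1)\to(0,1)\ \text{ and }\ (1,1)\to(1,0),
\]
and likewise their reversals. The unlabeled jumps and the sum $\eta^1+\eta^2$ are unchanged. We call these data the \emph{skeleton}. The skeleton determines the strands and the product of the two densities. So switching preserves $\m_\Lambda\otimes\m_\Lambda$, and switching loops preserves $\m_\Lambda^{b^1}\otimes\m_\Lambda^{b^2}$.

When $\gamma=1$, strands are oriented. An interval points forward in time if $\eta^1_x=1$, and backward otherwise. A jump of $\eta^1$ points in the direction in which the particle moves, and a jump of $\eta^2$ points against it. The transitions above show that these directions are consistent along a strand.

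\begin{proof}[Proof of Lemma \ref{wick}]
It suffices to prove both inequalities on a large torus, where the same representation holds without boundary jumps. The first is immediate, since all weights are nonnegative.

For the second, insert $V_zV^*$ in replica $1$ at time $t_0$, and insert nothing in replica $2$. Let $S\subset\Delta+z$ and $S'\subset\Delta$ be the sets of sites whose occupation is changed by the insertion. The strands are now loops and paths, and the paths pair up the points of $(S\cup S')\times\{t_0\}$. Some path joins $S$ to $S'$. If $\gamma<1$, this is because $|S|$ is odd. If $\gamma=1$, each path runs from a site where a particle is created to one where a particle is removed, and $S$ has unequal numbers of these.

Switch such a path, with endpoints $x\in S$ and $y\in S'$. This moves the discontinuities at $x$ and $y$ to replica $2$. For fixed $x,y$, the map is injective and preserves weight. Writing $\langle\cdot\rangle$ for the torus state, we get
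\[
\langle V_zV^*\rangle\le\sum_{x\in S,\,y\in S'}\Big\langle\prod_{u\in(S\cup S')\setminus\{x,y\}}\sigma^1_u\Big\rangle\langle\sigma_x^1\sigma^1_y\rangle.
\]
All the expectations on the right lie in $[0,1]$, and the claim follows.
\end{proof}

\subsection{Rewiring}
Call two distinct jumps on $\partial\Delta$ \emph{compatible} if $\gamma<1$, or if $\gamma=1$ and one points into $\Delta$ while the other points out.

\begin{lemma}\label{rewire}
Let $\Delta=\Lambda_n$ with $n$ odd. Let $b^1,b^2$ be sets of jumps on $\partial\Delta$ with $Z_\Delta^{b^1}Z_\Delta^{b^2}>0$. Suppose there are at most $n^d$ of these jumps in total, at distinct times different from $t_0$. If two of them, $a$ and $a'$, are compatible, then with positive $\pi_\Delta^{b^1}\otimes\pi_\Delta^{b^2}$-probability a strand in $\Delta$ joins $a$ to $a'$ and passes through $(0,t_0)$.
\end{lemma}

\begin{proof}
Call the $n^d$ sites of $\Delta$ with all coordinates even \emph{terminals}, and call the remaining sites the \emph{corridor}. Since $d\ge2$, the corridor is connected. It contains every site incident to $\partial\Delta$ and every neighbor of a terminal. Assign the terminal $0$ to both $a$ and $a'$, and distinct other terminals to the other boundary jumps.

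A \emph{run} from $u$ to $v$ is a quick succession of jumps of one replica along a self-avoiding path from $u$ to $v$ whose intermediate sites are in the corridor. If those sites are empty beforehand, the run flips $u$ and $v$ and leaves the intermediate sites empty. When $\gamma<1$, every run is allowed. When $\gamma=1$, a run is allowed if $u$ is occupied and $v$ is empty.

Call a boundary jump a creation or a removal according to its sign in $\Delta$. In each replica the number of boundary jumps is even, and for $\gamma=1$ half of them are creations. This follows from $Z_\Delta^{b^i}>0$. We build each replica from two kinds of runs.
\begin{enumerate}
\item[(i)] Just after each creation, run from its site to its terminal. Just before each removal, run from its terminal to its site.
\item[(ii)] Pair up the boundary jumps of the replica. Pair creations with removals if $\gamma=1$, and pair $a$ with $a'$ if they belong to the same replica. For each pair other than $\{a,a'\}$, add a run between the two terminals. If $\gamma=1$, it starts at the terminal of the creation.
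\end{enumerate}
Schedule all runs in disjoint short time intervals avoiding $t_0$. The runs in (i) flip the origin twice. Let $T$ be the arc of $\T$ between these two flips that contains $t_0$, and schedule the runs in (ii) outside $T$. The corridor is empty between runs.

In each replica, a terminal is flipped twice or not at all, so its occupation function is determined up to complementation. For $\gamma=1$, declare a flipped terminal occupied from the time a run arrives until a run leaves. Then all runs are allowed. In every other case, either choice is allowed.

We claim that the replicas can be made to disagree on $\{0\}\times T$. If $\gamma<1$, or if $a$ and $a'$ belong to the same replica, we are free to complement one replica at the origin. Otherwise, compatibility means that $a$ and $a'$ are both creations or both removals. Then $T$ begins with a flip of one replica and ends with a flip of the same sign in the other, so they disagree on $T$.

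The strand starting at $a$ now follows its run to the origin, traverses $T$, and follows the run of $a'$. The construction works for an open set of interior jump times, so it has positive probability.
\end{proof}

\subsection{Infinite strands have the same statistics}
Let $(c,\zeta)$ be thermal, with two replicas. A \emph{statistic} is a bounded measurable function $g(c,\zeta,j)$ of a jump $j$ on an infinite strand that is unchanged when all its arguments are translated together. It is \emph{local} if it depends only on the data within a fixed distance of $j$. Write $P(j)$ for the strand of $j$. Let $\mathcal J$ be the set of jumps of infinite strands on the edges $\{0,e_1\},\dots,\{0,e_d\}$.

The formula $g\mapsto\E\sum_{j\in\mathcal J}g(j)$ defines a finite measure on configurations with a marked jump. Equip the marked jump with a uniformly random direction along its strand. Moving the mark one step in that direction is a translation-equivariant bijection of directed jumps. So by the mass transport principle, this move followed by recentering preserves the measure. By Birkhoff's theorem, almost surely the averages of $g$ along the two ends of every infinite strand $P$ converge to a common value $g^*(P)$. The same invariance gives
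\begin{equation}\label{mtp}
\E\sum_{j\in\mathcal J}\psi(P(j))\,g(j)=\E\sum_{j\in\mathcal J}\psi(P(j))\,g^*(P(j))
\end{equation}
for any bounded, translation-equivariant function $\psi$ of strands. Here $\psi$ may also depend on i.i.d.\ labels attached to the strands.

\begin{prop}\label{indist}\leavevmode
\begin{enumerate}
\item[(a)] For each statistic $g$, almost surely $g^*(P)$ is the same for all infinite strands $P$.
\item[(b)] Almost surely, every infinite strand meets $\Z^d\times\{t_0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Delta=\Lambda_n$ with $n$ odd. A \emph{tail} is a half-infinite piece of a strand that starts at a jump on $\partial\Delta$ and stays outside $\Delta$. An infinite strand that visits $\Delta$ has two tails. When $\gamma=1$, one of them points in and the other out. The tails, and the averages of a local statistic along them, are determined by $c$ and the exterior of $\Delta$. By Markov's inequality, $\partial\Delta$ carries at most $n^d$ jumps with probability tending to one.

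Suppose (a) fails for a local $g$. Then for large $n$, the following exterior event has positive probability: there are at most $n^d$ boundary jumps, and two tails with different averages start at compatible jumps. By Lemmas \ref{dlr} and \ref{rewire}, these tails are joined inside $\Delta$ with positive probability. This produces a strand whose two ends have different averages, a contradiction.

A general statistic is an $L^1$-limit of local statistics $g_k$ under the measure above. Averaging is an $L^1$-contraction, so along a subsequence, $g_k^*\to g^*$ on all infinite strands almost surely. This proves (a).

For (b), let $g(j)$ indicate that one of the two intervals adjacent to $j$ contains time $t_0$. Suppose that with positive probability some infinite strand has $g^*=0$. Joining its two tails by Lemma \ref{rewire}, we obtain with positive probability a strand on which $g^*=0$ but $g\not\equiv0$. This contradicts \eqref{mtp} with $\psi=\one_{\{g^*=0\}}$.
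\end{proof}

\section{Comparison of Two Replicas}\label{compare_sec}

\subsection{Statement and notation}
\begin{prop}\label{compare}
Let $F$ be a bounded, real, local, half-time function. Every thermal pair $(c,\eta)$ satisfies $\E[c_0F(\eta)]=\E[c_0]\,\mu(F)$.
\end{prop}

Let $\eta^2=\eta$, and let $\eta^1$ have law $\mu$ and be independent of $(c,\eta^2)$. Put $\zeta=(\eta^1,\eta^2)$. Then $(c,\zeta)$ is thermal, because relative entropy is additive. For $k\in\{0,1,\dots,\infty\}$, let $\mathsf K_k$ be the event that there are exactly $k$ infinite strands. It suffices to show that for each $k$,
\begin{equation}\label{goal}
\E[\one_{\mathsf K_k}c_0F(\eta^1)]=\E[\one_{\mathsf K_k}c_0F(\eta^2)].
\end{equation}
We write $F_z$ for the translate of $F$ by $z$, and we assume that $F$ is a function of $\eta_{\Lambda_s}$.

\subsection{Zero or infinitely many infinite strands}
By Lemma \ref{dlr}, switching all loops inside $\Lambda_n$ preserves the law of $(c,\zeta)$. Letting $n\to\infty$, we see that switching all finite loops preserves it too. Call the result $\zeta^\circ$.

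Give the infinite strands i.i.d.\ labels $U_P$, uniform on $[0,1]$. Let $\zeta_t$ be obtained from $\zeta$ by switching those with $U_P\le t$. The first replica of $\zeta_1$ is the second replica of $\zeta^\circ$, and $\mathsf K_k$ depends only on the skeleton. So the two sides of \eqref{goal} are $\phi(0)$ and $\phi(1)$, where
\[
\phi(t)\coloneqq\E[\one_{\mathsf K_k}f_0(\zeta_t)],\qquad f_z(\zeta)\coloneqq c_zF_z(\eta^1).
\]
This proves \eqref{goal} for $k=0$. We now show that $\phi$ is constant for $k=\infty$.

\begin{lemma}
For each $t$, the pair $(c,\zeta_t)$ is thermal.
\end{lemma}

\begin{proof}
Translation invariance is clear. In $\Lambda=\Lambda_n$, the pairs $\zeta_t$ and $\zeta$ differ by switching some of the paths that end on $\partial\Lambda$. Let $N$ be the number of these paths, so that $\E N=O(|\partial\Lambda|)$. The reference measure $\Law(c_\Lambda)\otimes\pi_\Lambda^{\otimes2}$ is preserved by these switchings. Let $u$ and $v$ be the densities of $(c,\zeta)$ and $(c,\zeta_t)$ in $\Lambda$ with respect to it. They have the same average $\bar u$ over the $2^N$ switchings. Hence $v\le2^N\bar u$, and
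\[
\int v\log v\le(\log2)\,\E N+\int\bar u\log\bar u\le(\log2)\,\E N+\int u\log u=o(|\Lambda|).\qedhere
\]
\end{proof}

Let $\zeta^P$ denote $\zeta$ with the strand $P$ switched, and put $\nabla_Pf_z(\zeta)=f_z(\zeta^P)-f_z(\zeta)$. Let $J_z$ be the set of jumps incident to $\Lambda_s+z$. An infinite strand can affect $f_z$ only if it contains a jump of $J_z$. Given $(c,\zeta)$, the expectation of $f_0(\zeta_t)$ is a polynomial in $t$ with derivative bounded by $2\|F\|_\infty|J_0|$, which is integrable. So $\phi$ is Lipschitz, and Russo's formula gives
\[
\phi'(t)=\E\Big[\one_{\mathsf K_\infty}\sum_{P\text{ infinite}}\eps_P\nabla_Pf_0(\zeta_t)\Big],\qquad t\in(0,1),
\]
where $\eps_P=1$ if $U_P>t$ and $\eps_P=-1$ otherwise. Define the statistic
\[
g(c,\zeta,j)\coloneqq\sum_{z:\,j\in J_z}\frac{\nabla_{P(j)}f_z(\zeta)}{|P(j)\cap J_z|}.
\]
By mass transport and then \eqref{mtp}, both applied to $\zeta_t$,
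\begin{equation}\label{derivative}
\phi'(t)=\E\Big[\one_{\mathsf K_\infty}\sum_{j\in\mathcal J}\eps_{P(j)}\,g(c,\zeta_t,j)\Big]
=\E\Big[\one_{\mathsf K_\infty}\,\Theta\sum_{j\in\mathcal J}\eps_{P(j)}\Big].
\end{equation}
Here $\Theta$ is the common value of $g^*$ on the infinite strands of $\zeta_t$, provided by Proposition \ref{indist}(a).

Condition on $(c,\zeta)\in\mathsf K_\infty$ and enumerate the infinite strands as $P_1,P_2,\dots$. Then $\Theta$ is a bounded measurable function of the i.i.d.\ signs $\eps_{P_i}$. Let $\Theta_i$ be its value after reversing the $i$th sign. Reversing one sign changes the law of the signs by a density bounded in terms of $t$. So $\Theta_i$ is almost surely defined, and approximating $\Theta$ by functions of finitely many signs shows that $\Theta_i\to\Theta$ in $L^1$.

On the other hand, switching $P_i$ negates $g$ at every jump of $P_i$. Since $\Theta$ can be computed along $P_i$, we have $\Theta_i=-\Theta$. Therefore $\Theta=0$. By \eqref{derivative}, $\phi$ is constant, which proves \eqref{goal} for $k=\infty$.

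\subsection{Finitely many infinite strands}
Fix $1\le k<\infty$ and $\eps>0$. For a cube $B$ centered at the origin, put
\[
\Phi_B(c,\eta)\coloneqq\frac1{|B|}\sum_{z\in B}c_zF_z(\eta),\qquad\Phi_B^i\coloneqq\Phi_B(c,\eta^i),\qquad B^+\coloneqq B+\Lambda_s.
\]
By the ergodic theorem, $\Phi_B^i$ converges almost surely to a limit $\Phi_\infty^i$ as $B\uparrow\Z^d$. The event $\mathsf K_k$ is translation-invariant, so \eqref{goal} will follow if $\Phi^1_\infty=\Phi^2_\infty$ almost surely on $\mathsf K_k$.

For distinct sites $\mathbf x=(x_1,\dots,x_{2k})$, let $\mathsf G_{\mathbf x}\subset\mathsf K_k$ be the event that the infinite strands can be labeled $P_1,\dots,P_k$ so that, for each $i$:
\begin{itemize}
\item the points $(x_{2i-1},t_0)$ and $(x_{2i},t_0)$ lie on $P_i$;
\item the arc of $P_i$ between them contains all intervals and jumps of $P_i$ incident to $B^+$.
\end{itemize}

\begin{lemma}\label{droplet}
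For every $B$ and $\mathbf x$,
\[
\P\big(\mathsf G_{\mathbf x},\ |\Phi_B^2-\Phi_\infty^1|>\eps\big)\le\delta_B\coloneqq2\,\P\big(|\Phi_B^1-\Phi_\infty^1|\ge\eps\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Take a larger cube $B'\supset B$ that contains all the $x_i$, and put $\Delta=(B')^+$. For given $c$, consider the half-time event $\mathsf A(c)=\{\eta:|\Phi_B(c,\eta)-\Phi_{B'}(c,\eta)|>\eps\}$.

Suppose the $k$ pairs of points $(x_{2i-1},t_0),(x_{2i},t_0)$ lie on $k$ different boundary-to-boundary paths of $\zeta_\Delta$, one pair on each. Switch the $k$ arcs between these pairs, along with all loops of $\zeta_\Delta$ that visit $B^+$. Let $\mathsf E$ be the event that this operation is possible and that the new first replica lies in $\mathsf A(c)$.

After the operation, both replicas are discontinuous at time $t_0$ exactly at the sites $x_i$. In other words, each carries the insertion $O=\prod_i\sigma^1_{x_i}$. The operation preserves the skeleton, and the skeleton determines what was switched. So it is injective and preserves weight. It also leaves $b^1$ and $b^2$ unchanged. Hence
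\[
(\m_\Delta^{b^1}\otimes\m_\Delta^{b^2})(\mathsf E)\le\m_\Delta^{b^1,O}(\mathsf A(c))\,\m_\Delta^{b^2,O}(1).
\]
By Lemma \ref{dlr}, the independence of $\eta^1$, and Lemma \ref{insert}(b),
\[
\P(\mathsf E\mid c)\le\mu(\mathsf A(c))^{1/2}\,\E[Q(\eta^2)\mid c].
\]
Let $\rho=\E\,\mu(\mathsf A(c))=\P(|\Phi^1_B-\Phi^1_{B'}|>\eps)$. We split according to whether $\mu(\mathsf A(c))>\rho^{1/2}$. Markov's inequality and Lemma \ref{insert}(a) give
\begin{equation}\label{Ebound}
\P(\mathsf E)\le\rho^{1/2}+\rho^{1/4}\le2\rho^{1/4}.
\end{equation}

Now let $B'\uparrow\Z^d$. On $\mathsf G_{\mathbf x}$, the operation is eventually possible and does not depend on $B'$. The new first replica agrees with $\eta^2$ on $B^+$, and with $\eta^1$ outside a finite set. So its average over $B$ is $\Phi_B^2$, while its average over $B'$ tends to $\Phi^1_\infty$. On the event in the lemma, $\mathsf E$ therefore occurs for all large $B'$. Fatou's lemma and \eqref{Ebound} complete the proof.
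\end{proof}

It remains to show that $\mathsf G_{\mathbf x}$ holds for a proportion of the tuples $\mathbf x$ that does not shrink as $B$ grows. Call $x$ a \emph{crossing} of a strand if the strand contains $(x,t_0)$. Given $\alpha>0$, call $x$ \emph{$n$-extreme} if it is a crossing of an infinite strand and, on one side of $(x,t_0)$, that strand has fewer than $\alpha|\Lambda_n|$ crossings in $x+\Lambda_n$.

Order the crossings of one strand in $[1,n]^d$ along the strand. Only the first and last $\alpha|\Lambda_n|+1$ of them can be $n$-extreme. By translation invariance,
\begin{equation}\label{extreme}
\P(\mathsf K_k,\ 0\text{ is $n$-extreme})\le2k(\alpha|\Lambda_n|+1)/n^d.
\end{equation}

Suppose that $p_0\coloneqq\P(\mathsf K_k,\,|\Phi^1_\infty-\Phi^2_\infty|>2\eps)>0$. We make four choices, in order. Each excludes a subset of $\mathsf K_k$ of probability at most $p_0/5$.
\begin{enumerate}
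\item By Proposition \ref{indist}(b), choose $r$ so that every infinite strand has a crossing in $\Lambda_r$.
\item By \eqref{extreme}, choose $\alpha$ so that, for each large $n$, no site of $\Lambda_r$ is $n$-extreme.
\item Take any $B$ so large that $|\Phi_B^2-\Phi_\infty^2|\le\eps$.
\item On each infinite strand, consider the shortest arc containing all its intervals and jumps incident to $B^+\cup\Lambda_r$. Take any $n$ so large that each of these arcs has at most $\alpha|\Lambda_n|/2$ crossings.
\end{enumerate}
An event of probability at least $p_0/5$ remains. On it, $|\Phi_B^2-\Phi^1_\infty|>\eps$, and every infinite strand has at least $\alpha|\Lambda_n|/2$ crossings in $\Lambda_{n+r}$ on each side of its arc. So $\mathsf G_{\mathbf x}$ occurs for at least $(\alpha|\Lambda_n|/2)^{2k}$ tuples $\mathbf x\in\Lambda_{n+r}^{2k}$. Summing Lemma \ref{droplet} over $\mathbf x$ and letting $n\to\infty$, we obtain
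\[
(p_0/5)(\alpha/2)^{2k}\le\delta_B.
\]
The left side does not depend on $B$, while $\delta_B\to0$ as $B\uparrow\Z^d$. This is a contradiction, so $p_0=0$. Since $\eps$ was arbitrary, \eqref{goal} holds. Proposition \ref{compare} is proved.\qed

\section{Proof of Rigidity}\label{final_sec}

A general KMS state is not known in advance to come from a positive path measure. We therefore use the path measures only to estimate exponential moments under $\langle\cdot\rangle_\Lambda$, and we reach KMS states through Theorem \ref{kms}(d).

\subsection{An exponential estimate}
\begin{lemma}\label{expo}
Let $F$ be as in Proposition \ref{compare} and let $\eps>0$. For all sufficiently small $\lambda>0$,
\[
\limsup_{n\to\infty}\ \sup_c\ \frac1{|\Lambda_n|}\log\pi_{\Lambda_n}\Big(\exp\Big(\lambda\sum_zc_z\big(F_z-\mu(F)\big)\Big)\Big)\le\eps\lambda.
\]
The supremum is over sign fields supported on $\Lambda_{n-s}$.
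\end{lemma}

\begin{proof}
Otherwise there are $\lambda_j\downarrow0$, $n_j\to\infty$, and fields $c^{(j)}$ such that $Y_j=\sum_zc^{(j)}_z(F_z-\mu(F))$ satisfies $\log\pi_{\Lambda_{n_j}}(e^{\lambda_jY_j})\ge\eps\lambda_j|\Lambda_{n_j}|$. Let $\nu_j$ be the probability measure proportional to $e^{\lambda_jY_j}\pi_{\Lambda_{n_j}}$. Then
\[
0\le D(\nu_j\|\pi_{\Lambda_{n_j}})\le\lambda_j\big(\nu_j(Y_j)-\eps|\Lambda_{n_j}|\big)\le2\lambda_j\|F\|_\infty|\Lambda_{n_j}|.
\]
So Lemma \ref{limit} applies, and $\nu_j(Y_j)\ge\eps|\Lambda_{n_j}|$. The limiting thermal pair has $\E[c_0(F-\mu(F))]\ge\eps$, contrary to Proposition \ref{compare}.
\end{proof}

\subsection{Operators as functions of the path}
Fix $\Delta=\Lambda_s$. In this subsection, $C$ denotes constants that depend only on $\Delta$ and the parameters of the model. Let $\Pi$ be the matrix whose $(\xi,\xi')$ entry is $1$ if $|\xi\rangle\langle\xi'|$ is invariant, and $0$ otherwise. An invariant operator $A$ on $\Delta$ with $\|A\|\le1$ satisfies $|A|\le\Pi$ entrywise.

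Given the jumps on $\partial\Delta$, let $U_-$ and $U_+$ be the evolution operators in $\Delta$ over $[-\beta/4,0]$ and $[0,\beta/4]$. Each is a time-ordered product of factors $e^{-tH_\Delta}$, with a one-site raising or lowering operator at each boundary jump. For invariant $A$ on $\Delta$, define the half-time function
\[
\hat A(\eta)\coloneqq\frac{\langle\xi_+|U_+AU_-|\xi_-\rangle}{\langle\xi_+|U_+U_-|\xi_-\rangle},\qquad\xi_\pm\coloneqq(\eta_x(\pm\beta/4))_{x\in\Delta}.
\]
Let $\tau$ be the distance from time $0$ to the nearest jump on $\partial\Delta$, capped at $\beta/4$.

Two occupation patterns with $\Pi(\xi,\xi')=1$ have the same particle number if $\gamma=1$, and the same parity if $\gamma<1$. In both cases they are connected by at most $\kappa=\kappa(\Delta)\ge1$ jumps in $\Delta$. Consequently, entrywise,
\[
e^{-\tau H_\Delta}\,\Pi\,e^{-\tau H_\Delta}\le C\,\Pi\le C\tau^{-\kappa}e^{-2\tau H_\Delta}.
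\]
So for $\tau>0$, the numerator of $\hat A$ vanishes whenever the denominator does. Moreover, if $\|A\|\le1$,
\begin{equation}\label{hatbound}
|\hat A|\le\hat\Pi\le C\tau^{-\kappa}.
\end{equation}

Call a set $X$ of sites \emph{sparse} in $\Lambda$ if it lies in one residue class modulo $2s+2$ and $\Delta+z\subset\Lambda$ for all $z\in X$. The translates $\Delta+z$ are then disjoint and share no boundary edges. Insert $O=\prod_{z\in X}A_z$ at time $0$, and integrate out the interiors of the boxes $(\Delta+z)\times I$. For any bounded function $\psi$ of the jumps on their boundaries, we get
\begin{equation}\label{represent}
Z_\Lambda^{-1}\m_\Lambda^O(\psi)=\pi_\Lambda\Big(\psi\prod_{z\in X}\hat A_z\Big).
\end{equation}
For $A=\Pi$, this extends to all $\psi\ge0$ by monotone convergence.

\begin{lemma}\label{tail}
Put $\varrho=1+1/(4\kappa)$ and $W=\hat\Pi\,\one_{\{\hat\Pi>M\}}$, where $M\ge1$. There are constants $\delta(M)\to0$ as $M\to\infty$ such that, for every $\Lambda$ and every sparse $X$,
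\[
\pi_\Lambda\Big(\prod_{z\in X}W_z^\varrho\Big)\le\delta(M)^{|X|}.
\]
\end{lemma}

\begin{proof}
By \eqref{hatbound},
\[
W^\varrho\le M^{-1/(4\kappa)}\hat\Pi^{1+1/(2\kappa)}\le CM^{-1/(4\kappa)}\,\hat\Pi\,\tau^{-1/2}.
\]
Let $v(t)=\max\{1,(\beta/(4|t|))^{1/2}\}$, where $|t|$ is the distance to $0$ in $\T$. Then $\tau^{-1/2}$ is at most $C$ times the product of $v$ over the times of the jumps on $\partial\Delta$. By \eqref{represent}, it suffices to show that $Z_\Lambda^{-1}\m_\Lambda^O(\psi)\le C^{|X|}$, where $O=\prod_{z\in X}\Pi_z$ and $\psi$ is the product of $v$ over the jumps on all the sets $\partial(\Delta+z)$.

Including the factor $\psi$ amounts to adding the time-dependent term $-(v(t)-1)K_e$ to $\hat H_\Lambda$ for each of these edges. For $e\in\partial\Lambda$ we read $K_e$ as $2\sigma^1_{x(e)}$, so that $\|K_e\|\le2$ in all cases. Expanding in the added terms and applying \eqref{holder}, we find
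\[
Z_\Lambda^{-1}\m_\Lambda^O(\psi)\le\|\Pi\|^{|X|}\exp\Big(2|X|\,|\partial\Delta|\int_\T(v(t)-1)\,\dd t\Big).
\]
The integral is finite.
\end{proof}

\subsection{Final argument}
\begin{proof}[Proof of Theorem \ref{rigid}]
We may assume that $A$ is self-adjoint, acts on $\Delta=\Lambda_s$, and has norm at most $1$. Fix $M\ge1$ and put
\[
F=\operatorname{Re}\hat A\cdot\one_{\{\hat\Pi\le M\}},\qquad a=\mu(F).
\]
Let $X$ be sparse in $\Lambda=\Lambda_n$. Let $c_z$ be the sign of $\omega(A_z)-a$ for $z\in X$, and $0$ elsewhere. For $\lambda\in(0,\frac12)$, consider the positive operator
\[
S=\prod_{z\in X}(1+\lambda c_zA_z),
\]
whose factors commute.

First we bound $\langle S\rangle_\Lambda$ from below. Since $\|\hat H_\Lambda-H_\Lambda\|\le2|\partial\Lambda|$, Theorem \ref{kms}(d) gives $D(\omega_\Lambda\|\langle\cdot\rangle_\Lambda)\le8\beta|\partial\Lambda|$. Relative entropy does not increase when both states are restricted to the commutative algebra generated by $S$. The classical variational formula, together with $\log(1+u)\ge u-u^2$ for $|u|\le\frac12$, yields
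\begin{equation}\label{lower}
\log\langle S\rangle_\Lambda\ge\omega(\log S)-8\beta|\partial\Lambda|\ge\lambda\sum_{z\in X}c_z\,\omega(A_z)-\lambda^2|X|-8\beta|\partial\Lambda|.
\end{equation}

Next we bound it from above. By \eqref{represent}, $\langle S\rangle_\Lambda=\pi_\Lambda\big(\prod_{z\in X}(1+\lambda c_z\hat A_z)\big)$. Considering the cases $\hat\Pi_z\le M$ and $\hat\Pi_z>M$ separately, we have
\[
|1+\lambda c_z\hat A_z|\le e^{\lambda c_zF_z+\lambda^2M^2}(1+\lambda W_z).
\]
Since $W_z$ is either $0$ or at least $1$, convexity in $\lambda$ gives $(1+\lambda W_z)^\varrho\le1+4\lambda W_z^\varrho$. Expanding the product and using Lemma \ref{tail},
\[
\pi_\Lambda\Big(\prod_{z\in X}(1+\lambda W_z)^\varrho\Big)\le(1+4\lambda\delta(M))^{|X|}.
\]
Let $\varrho'$ be the exponent conjugate to $\varrho$. H\"older's inequality now gives
\begin{equation}\label{upper}
\log\langle S\rangle_\Lambda\le\lambda a\sum_{z\in X}c_z+\frac1{\varrho'}\log\pi_\Lambda\Big(e^{\varrho'\lambda\sum_zc_z(F_z-a)}\Big)+\big(\lambda^2M^2+4\lambda\delta(M)\big)|X|.
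\end{equation}

Combine \eqref{lower} and \eqref{upper}, and sum over the $(2s+2)^d$ residue classes $X$ in $\Lambda_{n-s}$. Given $\eps>0$, Lemma \ref{expo} shows that for all small $\lambda$,
\[
\limsup_{n\to\infty}\frac1{|\Lambda_n|}\sum_{z\in\Lambda_n}|\omega(A_z)-a|\le(2s+2)^d\eps+\lambda(1+M^2)+4\delta(M).
\]
Letting $\lambda\to0$ and then $\eps\to0$, we may replace the right side by $4\delta(M)$. The number $a$ does not depend on $\omega$, so the same bound applied to $\bar\omega$ gives $|\bar\omega(A)-a|\le4\delta(M)$. Therefore
\[
\limsup_{n\to\infty}\frac1{|\Lambda_n|}\sum_{z\in\Lambda_n}|\omega(A_z)-\bar\omega(A)|\le8\delta(M),
\]
and we let $M\to\infty$.
\end{proof}

\section*{List of Symbols}
\begin{center}
\begin{tabular}{lll}
Notation & Section & Description\\\hline
$G$, $R_\theta$ & \ref{intro} & symmetry group and its action\\
$m^*$, $\omega^+$ & \ref{intro} & spontaneous magnetization and the state attaining it\\
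$\bar\omega$ & \ref{rigid_sec} & limit of Gibbs states on tori\\
$\m_\Lambda$, $\pi_\Lambda$ & \ref{path_sec} & path measure, unnormalized and normalized\\
$\m^b_\Lambda$, $\m_\Lambda^O$ & \ref{path_sec} & path measure with fixed boundary jumps, or an insertion\\
$\mu$ & \ref{path_sec} & reference path measure on $\Z^d$\\
$c$ & \ref{path_sec} & field of signs\\
$I$, $t_0$ & \ref{path_sec} & half of the time circle, and the time opposite its center\\
$\zeta$, $g^*(P)$ & \ref{strand_sec} & pair of replicas, and average of a statistic along a strand\\
$\hat A$ & \ref{final_sec} & path function representing the operator $A$
\end{tabular}
\end{center}

\end{document}
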